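\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\CC{\mathcal C}
\def\A{\mathcal A}
\def\V{\mathcal V}
\def\om{\overline{\mathcal M}}
\def\db{\bar\partial}
\def\ii{\sqrt{-1}}
\def\tr{\operatorname{tr}}
\def\End{\operatorname{End}}
\def\pf{\noindent{\bf Proof. }}
\def\epf{ q.e.d.\par\medskip}

\begin{document}
\title[Orbifold Gromov-Witten theory with normal crossings]
{Orbifold Gromov-Witten theory relative to normal crossing divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

To compute Gromov-Witten invariants by degeneration one needs relative
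invariants, which count curves with prescribed tangency along a divisor.
For a smooth divisor in a manifold they go back to \cite{LR,IP,Li}.
Chen, Li, Sun and Zhao \cite{CLSZ} treated a smooth divisor in a
symplectic orbifold: they proved that the moduli space of relative
stable maps is compact and has a virtual fundamental cycle (see
\cite{AF} for the algebraic case). Degenerations with more than two
pieces, however, lead to divisors with normal crossings. In this paper
we construct the theory for such divisors in any compact symplectic
orbifold, in all genera. We also prove that it extends the algebraic
logarithmic theory.

We begin with the absolute theory. Let $(X,\omega)$ be a compact
symplectic orbifold of dimension $2n$, not necessarily effective, with a
tame almost complex structure $J$. Its inertia orbifold is a union of
sectors $X_{(\gamma)}$ with degree shifting numbers $\iota_{(\gamma)}$.
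Given a genus $g$, a class $A\in H_2(|X|,\Z)$ and sectors
$\boldsymbol\gamma=(\gamma_1,\dots,\gamma_m)$, Chen and Ruan \cite{CR}
define the space $\om_{g,\boldsymbol\gamma,A}(X)$ of stable maps
$u:\CC\to X$.

Now let $D=D_1\cup\dots\cup D_N$ be a simple normal crossing symplectic
divisor. We use a class of almost complex structures which we call
{\em admissible} (\S\ref{s2}). For these, $D_i$ is cut out by a section
$s_i$ of a line bundle $L_i$ with $\db_Js_i=0$. Prescribe a fractional
contact order $\ell_{ij}\in\Q_{\ge0}$ with $D_i$ at the $j$-th marked
point, and set $\Gamma=(g,A,\boldsymbol\gamma,(\ell_{ij}))$. We define
$\om_\Gamma(X,D)$ to be the set of stable maps $u$ for which the system
$(\CC,u^*L_i,u^*s_i)$ is a limit of systems on smooth curves with exactly
these vanishing orders (Definition \ref{def_rel}). The map $u$ itself
need not be smoothable.

\begin{theorem}\label{main}
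Let $D$ be a simple normal crossing symplectic divisor in a compact
symplectic orbifold $(X,\omega)$. Admissible almost complex structures
exist. For each of them and each $\Gamma$, the space $\om_\Gamma(X,D)$ is
compact and metrizable, and it has a virtual fundamental cycle of complex
dimension
\begin{equation}\label{vdim}
d=c_1(A)+(3-n)(g-1)+m-\sum_j\iota_{(\gamma_j)}-\sum_{i,j}\lfloor\ell_{ij}\rfloor .
\end{equation}
The invariants \eqref{inv} below depend only on $(X,D)$ and the
deformation class of $\omega$.
\end{theorem}

The $j$-th evaluation map takes values in the part of $X_{(\gamma_j)}$
that lies on every $D_i$ with $\ell_{ij}>0$. For cohomology classes
$\alpha_j$ on these spaces, the invariants are
\begin{equation}\label{inv}
\int_{[\om_\Gamma(X,D)]^{vir}}\prod_{j=1}^m ev_j^*\alpha_j\;\psi_j^{a_j},
\end{equation}
where $\psi_j$ is the cotangent class of the coarse curve. Divisors
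whose components cross themselves are covered too, by a canonical
blow-up (Corollary \ref{nonsimple}).

By a projective orbifold we mean a smooth Deligne-Mumford quotient stack
with projective coarse space, equipped with a K\"ahler form.

\begin{theorem}\label{comp}
Let $X$ be a projective orbifold and $D$ an algebraic simple normal
crossing divisor. Then $[\om_\Gamma(X,D)]^{vir}$ is the homology class of
the algebraic virtual cycle defined by $T_X(-\log D)$ (see
\S\ref{s_alg}). If $X$ is a manifold, it is the push-forward of the
virtual class of the space of stable log maps of \cite{GS,AC}.
\end{theorem}

In particular, the logarithmic invariants \eqref{inv} of a projective
manifold with a simple normal crossing divisor are symplectic deformation
invariants of the pair.

Suppose next that $X_t$ degenerates to a simple normal crossing union of
any number of orbifolds. We obtain the degeneration formula
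\begin{equation}\label{deg}
[\om(X_t)]^{vir}=\sum_{\tau\ \mathrm{rigid}}\mu(\tau)\,[\om_\tau]^{vir},
\end{equation}
a sum over rigid tropical types with explicit integer multiplicities
(Theorem \ref{degthm}).

The method is to write $X=[P/H]$ in such a way that the $s_i$ form a
holomorphic submersion $P\to\C^N$. A stable map then consists of algebraic
data (a curve, a bundle and $N$ sections) and a holomorphic section of a
family of almost complex manifolds. The tangency conditions involve only
the algebraic data. The analysis involves only ordinary nodes, and the
target is never expanded.

We study the pairs $(X,D)$ in \S\ref{s2} and recall the absolute theory in
\S\ref{s3}. Compactness is proved in \S\ref{s4}. The virtual cycle is
constructed in \S\ref{s5}, where the proofs of Theorems \ref{main} and
\ref{comp} are completed. Formula \eqref{deg} is the subject of
\S\ref{s6}, and the appendix proves the gluing theorem.

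\smallskip
Here is how these results relate to earlier work.
\begin{itemize}
\item For smooth $D$, formula \eqref{vdim} is the dimension formula of
\cite{CLSZ}. The compactification is a different one.
\item For manifolds, normal crossing divisors were studied by Ionel
\cite{I} using expansions, and by Parker \cite{Pk}, who constructs a
virtual class for exploded manifolds. Farajzadeh-Tehrani \cite{F1} proved
compactness of a space of log curves, for regularized or K\"ahler $J$, and
posed the problem of its virtual class; see also \cite{F2,F3}. As far as I
know, Theorem \ref{main} is new for orbifolds, and Theorem \ref{comp} is
new even for manifolds. The case of Theorem \ref{comp} in which $X$ is a
manifold and $D=\emptyset$ was proved, for his construction, by Siebert
\cite{Si}.
\item Working over the stack of curves with line bundles and sections is
an idea from algebraic geometry \cite{AMW,AW}, and \eqref{deg} is the
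analogue of the decomposition formula of \cite{ACGS}. Framings come from
the global Kuranishi charts of \cite{AMS,HS}. McLean and Ritter
\cite{MR} have announced such charts for absolute orbifold theory. The use
of merely topological thickenings follows \cite{P1}, and gluing through
boundary values follows \cite{RRS}.
\item Three things are not proved here. We do not compare our cycle with
those of \cite{CLSZ,Pk}. We do not split the terms of \eqref{deg} into
vertex contributions, as \cite{CLSZ} does for two pieces. We do not prove
invariance under blow-ups of strata in the symplectic category.
\end{itemize}

\section{Relative pairs with normal crossings}\label{s2}

\subsection{Neighborhood of the divisor}
Let $D$ be the image of a representable immersion $\tilde D\to X$ of a
compact symplectic orbifold of codimension two, with the induced form.
Extend the immersion to a local diffeomorphism $U\to X$, where $U$ is a
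neighborhood of the zero section of the normal bundle. A {\em normal
datum} is the germ along $\tilde D$ of a Hermitian line bundle $L\to U$, a
unitary connection $\nabla$, and a section $s$ vanishing on $\tilde D$
transversally and with the symplectic orientation.

Any two normal data are joined by a path. Indeed, we may identify $L$ with
the pull-back of the oriented normal bundle so that $ds$ is the identity
along $\tilde D$. The metric, the connection and the higher terms of $s$
are then chosen from convex sets.

In a chart of $X$, each branch $D_i$ of $D$ gives forms $\theta_i=\nabla s$
and $\Omega_i=\frac{\ii}2\theta_i\wedge\bar\theta_i$ near $D_i$.

\begin{defn}
$D$ is a {\em normal crossing symplectic divisor} if, for each point $x$
and each set $I$ of branches through $x$,
\begin{equation}\label{pos}
\omega^{n-|I|}\wedge\bigwedge_{i\in I}\Omega_i
\quad\mbox{is a positive multiple of $\omega^n$ at $x$.}
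\end{equation}
It is {\em simple} if $\tilde D=\bigsqcup_{i=1}^ND_i$ with each $D_i$
embedded. Deformations of $\omega$ are paths of symplectic forms satisfying
\eqref{pos}. An almost complex structure $J$ is {\em adapted} if, for some
normal datum, $\nabla s$ is $J$-linear near $\tilde D$. It is
{\em admissible} if it is also tamed by a deformation of $\omega$.
\end{defn}

Condition \eqref{pos} is the definition of \cite{FMZ}. It holds for every
smooth symplectic divisor. The complex structure of a K\"ahler pair is
admissible. For manifolds, the structures in the next proposition can be
obtained from the regularizations of \cite{FMZ}; we give a direct
argument.

\begin{prop}\label{exist}
Admissible structures exist, and any two are joined by a smooth path of
admissible structures.
\end{prop}

\pf Fix a normal datum.

{\em Step 1: deforming $\omega$.} Let
$\beta=\frac12\mathrm{Im}\langle\nabla s,s\rangle$, so that
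$d\beta=\Omega+O(|s|^2)$. Choose $\chi_\epsilon:[0,\infty)\to[0,1]$ equal to
$1$ near $0$, supported in $[0,\epsilon]$, with
$|r\chi_\epsilon'(r)|\le\epsilon$. Summing over branches, put
$$\omega_\epsilon=\omega+K\sum_i d\big(\chi_\epsilon(|s_i|)\beta_i\big)
=\omega+K\sum_i\chi_\epsilon(|s_i|)\,\Omega_i+O(K\epsilon).$$
We claim that, for $K$ large and then $\epsilon$ small, the segment from
$\omega$ to $\omega_\epsilon$ is a deformation, and that
\begin{itemize}
\item[$(*)$] each $T_xX$ has an $\omega_\epsilon$-tame complex structure for
which the $\theta_i$ of all branches through $x$ are complex linear.
\end{itemize}
These conditions are open. By compactness it suffices to check them for
the limits of the forms along sequences $\epsilon_k\to0$, $x_k\to x$. Such a
limit is $\omega_a=\omega+\sum a_i\Omega_i$, summed over the branches
through $x$, with $a_i\in[0,K]$. Expanding powers and using \eqref{pos}, we
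see that $\omega_a$ is nondegenerate and satisfies \eqref{pos}.

For $(*)$, let $I$ be the set of branches through $x_k$, so that $a_i=K$ for
$i\in I$. Let $V=\bigcap_{i\in I}T_xD_i$, of dimension $2p$, and let
$\omega'=\omega+\sum_{j\notin I}a_j\Omega_j$. The symplectic complement
$V^\perp$ is the same for $\omega'$ and $\omega_a$. For the components of
vectors $v,w$ in $V^\perp$ we have
$$\omega'(v^\perp,w^\perp)=
\frac{(\iota_w\iota_v\,\omega'^{\,p+1})|_V}{(p+1)\,\omega'^{\,p}|_V}.$$
The numerator and denominator have degree at most one in each $a_j$. By
\eqref{pos}, every square-free monomial has a positive coefficient in the
denominator. So $\omega'$ is bounded on
$V^\perp\cong\bigoplus_{i\in I}L_i$, independently of the $a_j\ge0$ and, by
compactness of the strata, of $x$. If $K$ exceeds this bound, then
$\omega_a=\omega'+K\sum_{i\in I}\Omega_i$ tames the complex structure of
$\bigoplus L_i$. Adding a compatible structure on $V$ proves the claim.

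{\em Step 2: patching.} Extend each structure in $(*)$ to a neighborhood,
keeping the $\theta_i$ linear. Average over local groups and patch by a
partition of unity. We get an endomorphism $a$ of $TX$ with
$\omega_\epsilon(v,av)>0$ for $v\neq0$, and with $\theta_ia=\ii\,\theta_i$
near $D_i$. Following \cite{Go}, set
$$J=a(-a^2)^{-1/2}=\frac2\pi\int_0^\infty-(a-t^2a^{-1})^{-1}\,dt .$$
Then $J^2=-1$. The endomorphisms with $\omega_\epsilon(v,av)>0$ form a
convex cone which is preserved by $a\mapsto-a^{-1}$. Hence the integral shows
that $J$ is tame. It also shows that $\theta_iJ=\ii\,\theta_i$ near $D_i$.

{\em Step 3: paths.} Given admissible $J^0,J^1$, join their taming forms and
their normal data by paths that are constant near the ends. Apply Steps 1
and 2 over $X\times[0,1]$. At the ends $\Omega_i(v,J^kv)\ge0$, so
$\omega_\epsilon$ tames $J^k$ for small $\epsilon$. We may therefore take
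$a=J^k$ there, and then $J=J^k$.\epf

\subsection{Divisors that are not simple}
Call a holomorphic map from a smooth marked curve {\em nondegenerate} if it
meets $D$ only at marked points.

\begin{lemma}\label{blowup}
A tame adapted $J$, with its normal datum, determines a blow-up
$\hat X\to X$ which is an isomorphism over $X\setminus D$. The preimage
$\hat D$ of $D$ is simple, and $J$ lifts to a structure that is adapted to
$\hat D$ and tamed by a symplectic form. Nondegenerate maps to $(X,D)$ and
to $(\hat X,\hat D)$ correspond bijectively.
\end{lemma}

\pf In a chart with $k$ branches, let $P_0$ be the $(\C^*)^k$-bundle of frames
of the $L_i$. The connections give it an almost complex structure, and
$(s_i):P_0\to\C^k$ is an equivariant holomorphic submersion. Let
$\hat\C^k$ be the blow-up of the coordinate subspaces in order of increasing
dimension. This model is invariant under permutations. Where one
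coordinate is nonzero and is compared with the others, it restricts to the
model for $k-1$ times $\C^*$. So the almost complex spaces
$(P_0\times_{\C^k}\hat\C^k)/(\C^*)^k$ glue to an orbifold $\hat X$. The
divisor $\hat D_k$ over the $k$-fold locus is embedded. The lifted structure
is adapted, because toric divisors have equivariant holomorphic equations.

Choose a combination of the $\hat D_k$ that is relatively ample in the
model $\hat\C^n$. Over each chart of $X$ its line bundle has a connection
whose curvature is positive on complex lines in the kernel of
$T\hat X\to TX$. Patching by a partition of unity on $X$ preserves this
property. A small multiple of the curvature form, added to the pull-back
of the taming form, therefore tames the lifted structure.

Finally, a nondegenerate map lifts locally to $P_0$, and a disc in $\C^k$
that meets the torus lifts uniquely to $\hat\C^k$. If the contact orders at a
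marking are $\ell_{1}\ge\ell_{2}\ge\cdots$, the lift has contact order
$\ell_{k}-\ell_{k+1}$ with $\hat D_k$.\epf

From now on $D$ is simple and $J$ is admissible. Using $s$ as a
trivialization away from $D_i$, we extend the normal datum to line bundles
$L_i\to X$ with sections $s_i$ and connections such that
$\nabla^{0,1}s_i=0$ on $X$. This equation determines $\nabla^{0,1}$.

\section{Review of orbifold Gromov-Witten theory}\label{s3}

\subsection{Orbifold stable maps}
A {\em twisted curve} $\CC$ is a connected marked nodal orbifold curve with
cyclic isotropy, nontrivial only at markings and nodes, and with balanced
nodes. Its coarse curve is denoted by $C$. Markings are gerbes without chosen
sections, as in \cite{AGV}. In a versal deformation, a neighborhood of a node
is $[N_t/\Z_r]$, where
$$N_t=\{(x,y):xy=t,\ |x|\le1,\ |y|\le1\}$$
and $\Z_r$ acts with weights $(1,-1)$. For a vector bundle $V$ on $\CC$, the
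Riemann-Roch formula reads
$\chi(V)=(1-g)\,\mathrm{rk}\,V+\deg V-\sum_j\mathrm{age}_j(V)$.

A {\em stable map} is a representable holomorphic morphism $\CC\to X$ whose
coarse map is stable. A sequence $u_k$ {\em converges} to $u$ if the domains
are fibers of a versal deformation of the domain of $u$, over points tending
to the base point, and the maps together form a continuous orbifold morphism
on the resulting family over $\N\cup\{\infty\}$.

\begin{theorem}[{\cite[Theorem 2.3.8]{CR}; see also \cite[\S4.5]{CLSZ}}]\label{CR}
Every sequence in $\om_{g,\boldsymbol\gamma,A}(X)$ has a convergent
subsequence.
\end{theorem}

As usual, only compactness of a set containing the images is needed. In
particular the theorem applies to paths of tame structures and to proper
families of targets.

\subsection{A presentation of the pair}\label{s_P}
By \cite{P2}, there is a complex vector bundle $W\to X$ on whose fibers all
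local groups act faithfully. Approximating the taming form by a rational one,
we also find a line bundle $\Lambda\to X$ on which the local groups act
trivially and which has degree at least $3$ on each nonconstant holomorphic
curve. Choose connections on $W$ and $\Lambda$. Let $P\to X$ be the bundle
of frames of $L_1,\dots,L_N,\Lambda,W$, with structure group
$$H=(\C^*)^N\times\C^*\times GL_{\mathrm{rk}\,W}(\C).$$
Then $P$ is an almost complex manifold, $H$ acts properly and
holomorphically, and $X=[P/H]$. The sections define an equivariant map
$$s=(s_1,\dots,s_N):P\to\C^N .$$
It is holomorphic because $J$ is adapted. It is a submersion because the torus
moves the nonzero coordinates and the $D_i$ are transverse.

A holomorphic morphism $u:\CC\to X$ is the same as a holomorphic $H$-bundle
$Q=u^*P$ together with an equivariant holomorphic map $Q\to P$. It is
representable exactly when the total space of $Q$ has no isotropy.

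\section{Moduli space of relative orbifold stable maps}\label{s4}

\subsection{Relative stable maps}
Let $r_j$ be the order of $\gamma_j$. We assume that
$\sum_j\ell_{ij}=A\cdot D_i$ and that the fractional part of $\ell_{ij}$ is
the age of $L_i$ on $X_{(\gamma_j)}$. Otherwise the moduli space is empty.

\begin{defn}\label{def_rel}
A {\em system} is a twisted curve with $N$ holomorphic line bundles and a
section $\sigma_i$ of each. It is {\em nondegenerate} if the curve is smooth
and $\sigma_i$ vanishes only at the markings, to order $r_j\ell_{ij}$ in the
uniformizing coordinate at the $j$-th one. A stable map
$u\in\om_{g,\boldsymbol\gamma,A}(X)$ belongs to $\om_\Gamma(X,D)$ if
$(\CC,u^*L_i,u^*s_i)$ is the central fiber of a holomorphic family of systems
over a disc whose other fibers are nondegenerate.
\end{defn}

\subsection{Spaces of sections}
Let $B$ be a locally compact, second countable Hausdorff space. Let
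$\CC\to B$ be a family of twisted curves, by which we mean that it is locally
pulled back from a versal deformation by a continuous map.

\begin{defn}\label{target}
A {\em target} is a separated representable map $Y\to\CC$ which, over each
branch of each $\CC_b$, is a holomorphic submersion of almost complex
orbifolds, and which satisfies the following conditions.
\begin{itemize}
\item[(Y1)] Away from the nodes, $Y$ is locally a product over $\CC$. The
transition maps and almost complex structures depend continuously on $b$ in
$C^\infty_{loc}$.
\item[(Y2)] Near a $\Z_r$-fixed point over a node, $Y$ is equivariantly the
pull-back of a projection $U'\times U''\to U'$ by a continuous family of maps
$w_b:N_{t(b)}\to U'$. The projection and $w_b$ are holomorphic for almost
complex structures on $U'\times U''$ and $U'$ that depend continuously on $b$
in $C^\infty$.
\end{itemize}
\end{defn}

Targets can be pulled back along maps $B'\to B$. A smooth, separated,
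representable holomorphic morphism to a holomorphic family of twisted curves
is a target, with $U'$ a point.

Let $T^v$ be the vertical tangent bundle of $Y$. A {\em perturbation} is a
complex linear map $\lambda$ from a finite-dimensional space $E$ to the
sections of $\Lambda^{0,1}_{\CC/B}\otimes T^v$ over $Y$. These sections must
vanish over a neighborhood of the nodes and depend continuously on $b$ in
$C^\infty_{loc}$. Put
$$T=\{(b,u,e):\ u\mbox{ is a section of }Y_b,\ e\in E,\ \db u+\lambda(e)(u)=0\},$$
with the topology of uniform convergence of graphs. The subset $\{e=0\}$ is
the space of holomorphic sections.

At $\mathbf x=(b,u,e)$, the linearization in $u$ is a real Cauchy-Riemann
operator $D_{\mathbf x}$ on $u^*T^v$. Its index is $2\chi$, where
$\chi=\chi(u^*T^v)$. We call $\mathbf x$ {\em regular} if
$D_{\mathbf x}\oplus\lambda$ is onto. By unique continuation, any holomorphic
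section is made regular by a perturbation supported over small discs, one in
each component.

\begin{theorem}\label{glue}
The regular points form an open set $T^{reg}\subset T$. The map
$T^{reg}\to B$ is a topological submersion: locally it is a projection
$B\times\mathbb R^{2\chi+2\dim_\C E}\to B$. Deforming $D_{\mathbf x}$ to its
complex linear part orients the fibers continuously.
\end{theorem}

The proof is in the appendix. It follows that spaces of holomorphic sections
are locally compact.

Let $\mathfrak P$ be the stack of pairs $(\CC,Q)$ consisting of a twisted curve
and an $H$-bundle. It is algebraic and locally of finite type \cite{O,HR}. It is
smooth over the smooth stack of twisted curves, since $H^2$ vanishes on a
curve. A smooth chart of $\mathfrak P$ is versal for holomorphic families.

\begin{lemma}\label{gauge}
Let $u_b:\CC_b\to X$ be a continuous family of morphisms. Suppose they are
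holomorphic near the nodes and depend continuously on $b$ in $C^\infty_{loc}$
elsewhere. Give $u_b^*P$ the holomorphic structure defined by the connection.
Then, near any $b_0$, the family $(\CC_b,u_b^*P)$ is continuously isomorphic
to the pull-back of a holomorphic family by a continuous map.
\end{lemma}

\pf Extend $u_{b_0}^*P$ to a holomorphic bundle $Q$ on a versal deformation of
$\CC_{b_0}$. The bundle $\mathrm{Isom}(Q,u^*P)$ is a target, in which $w_b$ is
$u_b$ written in a chart of $X$. The linearization at the identity section over
$b_0$ is the $\db$-operator of $\mathrm{ad}\,Q$.

Choose $\mathrm{ad}\,Q$-valued forms $\lambda(e)$ spanning its cokernel. Take
them supported in discs over which the deformation and $Q$ are holomorphically
trivial, and constant in these trivializations. Adding $\lambda(e)$ to the
$\db$-operator gives bundles $Q^e$ that depend holomorphically on $e$ and on the
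curve. A point of $T$ is a holomorphic isomorphism $Q^e\cong u_b^*P$. By
Theorem \ref{glue}, $T\to B$ has a continuous local section.\epf

The same proof applies to any principal bundle with connection whose group is
a product of general linear groups.

\subsection{Framed systems}
We keep the names $L_i,\Lambda,W$ for the bundles associated to $Q$. Consider
the open substack of $\mathfrak P$ defined by the following conditions:
\begin{itemize}
\item the genus, degrees and isotropy representations at the markings are those
prescribed by $\Gamma$;
\item the total space of $Q$ has no isotropy;
\item $\Lambda$ descends to $C$, and
$\A=\omega_C(\sum p_j)\otimes\Lambda$ is ample, where the $p_j$ are the markings.
\end{itemize}
It contains $(\CC,u^*P)$ for each $u\in\om_{g,\boldsymbol\gamma,A}(X)$. It is a
countable increasing union of quasi-compact open substacks. By Theorem
\ref{CR} and Lemma \ref{gauge}, one of these, say $\mathfrak P_0$, contains all
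such pairs.

Fix $\kappa$ so large that, on $\mathfrak P_0$, the bundle $\A^\kappa$ is very
ample, and the bundles
\begin{equation}\label{list}
\A^\kappa,\quad L_i\otimes\A^\kappa,\quad\Lambda\otimes\A^\kappa,\quad W\otimes\A^\kappa
\end{equation}
have no $H^1$ and are generated by sections away from nodes and markings. A
{\em framing} is a basis of $H^0$ for each of them. Framed pairs form a principal
bundle $F\to\mathfrak P_0$ for a product $G^\C$ of general linear groups. Let
$G\subset G^\C$ be the product of the unitary groups.

\begin{lemma}
$F$ is a smooth separated algebraic space of finite type.
\end{lemma}

\pf Since $\CC=[Q/H]$, an automorphism of $(\CC,Q)$ is an equivariant
automorphism of the space $Q$. Suppose it preserves a framing. Then it is the
identity on $C$ and on the bundles \eqref{list} at general points. So it is the
identity on a dense open subset of $Q$, hence on $Q$. Thus $F$ is an algebraic
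space.

Now take two framed families over a discrete valuation ring, with isomorphic
generic fibers. Their coarse curves are the same flat limit $C$ in projective
space. Away from nodes and markings, the bundles \eqref{list} are pulled back by
maps to Grassmannians which agree generically, and hence agree. So the
isomorphism $Q_1\cong Q_2$ extends over the complement of finitely many closed
points of $C$. Each $Q_a$ is Cohen-Macaulay and affine over $C$, and the preimage
of these points has codimension two. Functions extend across it, and so does the
isomorphism.\epf

Let $B\to F$ be the space of tuples of sections $\sigma_i\in H^0(\CC,L_i)$. It is
affine and of finite type over $F$. The nondegenerate systems form a locally
closed subspace $B^\circ$. On $B^\circ$ the pairs $(L_i,\sigma_i)$ are determined
by the marked curve, up to unique isomorphism. Hence $B^\circ$ is smooth and
\begin{equation}\label{dimB}
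\dim B^\circ=3g-3+m-\chi(\mathcal O\oplus\End W)+\dim G^\C .
\end{equation}
Let $B_\Gamma$ be its closure. Regard $\sigma$ as an equivariant map $Q\to\C^N$,
and set
\begin{equation}\label{Y}
Y=\{(q,p)\in Q\times P:\ \sigma(q)=s(p)\}/H .
\end{equation}
In a local trivialization of $Q$, this is the pull-back of the holomorphic
submersion $s$ by $\sigma$. So $Y$ is a target over $\CC\to B$.

Let $S$ be the space of its holomorphic sections with class $A$ and sectors
$\boldsymbol\gamma$, and let $S_\Gamma$ be the part over $B_\Gamma$. By
\S\ref{s_P}, a point of $S$ is a stable map with a framing; stability follows from
the ampleness of $\A$. Every point of $B_\Gamma$ is the center of an arc whose
other points lie in $B^\circ$. Conversely, $\Lambda$, $W$ and the framing extend
along any deformation of a system. Therefore, as sets,
\begin{equation}\label{quot}
S/G^\C=\om_{g,\boldsymbol\gamma,A}(X),\qquad S_\Gamma/G^\C=\om_\Gamma(X,D).
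\end{equation}

\subsection{Compactness}

\begin{theorem}\label{compact}
The group $G^\C$ acts properly on $S$, with finite stabilizers, and the
bijections \eqref{quot} are homeomorphisms. The space $\om_\Gamma(X,D)$ is
compact and metrizable. The nondegenerate maps form an open subset of it.
\end{theorem}

\pf The stabilizers are the automorphism groups of stable maps, so they are
finite. To prove properness, suppose that $\mathbf x_k\to\mathbf x$ and
$\phi_k\mathbf x_k\to\mathbf x'$, with $\phi_k\in G^\C$. The coarse curve $C_k$
then has two projective embeddings, converging to the curves $C$ and $C'$ of
$\mathbf x$ and $\mathbf x'$. A subsequence of the product embeddings converges
to a stable map with marked domain $C''$.

The maps $C''\to C$ and $C''\to C'$ contract unstable rational components. They
give the same map $C''\to|X|$, namely the limit of the maps on $C_k$. Since
$\mathbf x$ and $\mathbf x'$ are stable, both are the stabilization of this map,
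so they contract the same components. But $C''$ is stable as a map to the
product, so no component is contracted. Thus $C\cong C''\cong C'$.

The identifications of the curves therefore converge, with derivatives, at smooth
points. The identifications of the $H$-bundles commute with convergent maps to
$P$. As $H$ acts properly on $P$, a subsequence of them converges at any finite
set of general points. A large such set detects all sections of the bundles
\eqref{list}. Hence $\phi_k$ and $\phi_k^{-1}$ are bounded, and the action is
proper. In particular $S/G^\C$ is locally compact, Hausdorff and second
countable, hence metrizable.

A convergent sequence in $S$ gives a convergent sequence of stable maps.
Conversely, apply Lemma \ref{gauge} to a convergent sequence of stable maps. We
obtain framings that converge in $F$ and for which the maps $Q\to P$ converge.
Composing with $s$, the sections $\sigma$ converge as well. So the sequence lifts
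to a convergent one in $S$. The topologies thus agree, and $S/G^\C$ is compact by
Theorem \ref{CR}. Finally, $B_\Gamma$ is closed in $B$ and $B^\circ$ is open in
$B_\Gamma$.\epf

\section{Virtual fundamental cycles}\label{s5}

\subsection{Virtual pull-back}
We write $H_*$ for rational Borel-Moore homology, the dual of compactly supported
\v Cech cohomology. The equivariant groups $H^G_*$ are defined by
finite-dimensional approximations of the Borel construction, as in \cite{EG}.
They are graded so that the fundamental class of a space has degree equal to its
dimension. We use proper push-forward, cap product with classes with supports,
and pull-back along an oriented topological submersion $\pi$. The last comes
from the isomorphism $\pi^!\Q\cong\Q[k]$, where $k$ is the fiber dimension. These
operations commute with one another and with base change
\cite[Chapter III]{KS}.

In this subsection $G$ acts on an arbitrary target $Y\to\CC\to B$, with $B$
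finite-dimensional. Let $S$ be an invariant open set of holomorphic sections on
which $\chi$ is constant.

\begin{prop}\label{pull}
There is a canonical map $Y^!:H^G_*(B)\to H^G_{*+2\chi}(S)$. For an equivariant
map $B'\to B$ and the pulled-back target, it commutes
\begin{itemize}
\item[(V1)] with push-forward, if $B'\to B$ is proper;
\item[(V2)] with pull-back, if $B'\to B$ is an oriented topological submersion.
\end{itemize}
\end{prop}

\pf Each point of $S$ is made regular by finitely many compactly supported forms.
By the Peter-Weyl theorem, these can be approximated by forms lying in
finite-dimensional representations of $G$. Regularity is open. So for each
relatively compact invariant open set $O\subset S$ there is one equivariant
perturbation $(E,\lambda)$ that is regular on $O$. Let $\mathrm{th}_E$ be the
equivariant Thom class of $E$, and let $\pi:T^{reg}\to B$ be the projection.
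Define
$$(Y^!\alpha)|_O=(e^*\mathrm{th}_E\cap\pi^*\alpha)|_O .$$

Let $E'$ be another perturbation, and regard $e'\in E'$ as a parameter. By
Theorem \ref{glue}, near $O$ the space $T$ for $E\oplus E'$ is an oriented
submersion over $B\times E'$. Its part over $e'=0$ is the space $T$ for $E$.
Capping first with $\mathrm{th}_{E'}$ shows that $E\oplus E'$ and $E$ give the
same class. So the class is independent of the perturbation. Since
$H^G_*(S)=\varprojlim H^G_*(O)$, this defines $Y^!$.

For (V1) and (V2), use the pulled-back perturbation. Its space of solutions is
$T\times_BB'$, and both claims follow from base change.\epf

\subsection{The virtual cycle}
We return to the target \eqref{Y}. Choose a compactly supported continuous
function $\varphi\ge0$ on $S$ which is nonzero somewhere on each orbit. By
properness,
$$\mathsf h(\mathbf x)=\int_{G^\C}\varphi(\phi^{-1}\mathbf x)\,\phi\phi^*\,d\phi$$
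is a continuous equivariant map from $S$ to positive Hermitian matrices. Let
$\hat S=S_\Gamma\cap\mathsf h^{-1}(1)$. Polar decomposition gives
$S_\Gamma\cong\hat S\times\ii\,\mathfrak g$ and $\hat S/G=\om_\Gamma(X,D)$. Since
the stabilizers are finite, pull-back along the orbifold principal bundle
$S_\Gamma\to\om_\Gamma(X,D)$ is an isomorphism
\begin{equation}\label{descend}
H_k(\om_\Gamma(X,D))\cong H^G_{k+2\dim G}(S_\Gamma).
\end{equation}

\begin{defn}
$[\om_\Gamma(X,D)]^{vir}$ is the class corresponding to $Y^![B_\Gamma]$ under
\eqref{descend}.
\end{defn}

We compute its dimension. The bundle $T^v$ is the kernel of the surjection
$ds:TP/H\to\bigoplus L_i$. The bundle $TP/H$ is an extension of $TX$ by
$\mathcal O^N\oplus\mathcal O\oplus\End W$. By Riemann-Roch,
$\chi(L_i)=1-g+\sum_j\lfloor\ell_{ij}\rfloor$. Hence
$$\chi=c_1(A)+n(1-g)-\sum_j\iota_{(\gamma_j)}
-\sum_{i,j}\lfloor\ell_{ij}\rfloor+\chi(\mathcal O\oplus\End W).$$
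Together with \eqref{dimB} and \eqref{descend}, this gives \eqref{vdim}.

\begin{lemma}\label{indep}
The virtual cycle does not depend on $\Lambda$, $W$, their connections,
$\mathfrak P_0$ or $\kappa$.
\end{lemma}

\pf A change of $\mathfrak P_0$ is covered by (V2). Given two choices, labelled
$1$ and $2$, run the construction with both sets of bundles and both framings.
Label the result $12$. By symmetry it suffices to compare $12$ with $1$. The map
$B_{12}\to B_1$ is smooth, $B_{12,\Gamma}$ is the preimage of $B_{1,\Gamma}$, and
$S_{12}\to S_1$ is a principal $G_2^\C$-bundle. We show that $Y_{12}^!$ of the
pull-back of any class $\alpha$ on $B_{1,\Gamma}$ is the pull-back of
$Y_1^!\alpha$.

Work over $B_{1,\Gamma}$ and near a relatively compact set of sections. Take
regular perturbations $E_1$ for $Y_1$ and $E_2$ for $Y_{12}$. We may choose them to
be restrictions of smooth forms on the bundles $Q\times_HP$ over the spaces $F$.
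Lift $E_1$ to $Y_{12}$ horizontally, using the connections on $\Lambda_2$ and
$W_2$. Let $T_1$ and $T_{12}$ be the regular solution spaces for $E_1$ and
$E_1\oplus E_2$, and let $T'=\{e_2=0\}\subset T_{12}$.

A point of $T'$ is a point of $T_1$, with underlying map $u$, together with a second
framing for the holomorphic bundles $u^*\Lambda_2$ and $u^*W_2$. By Lemma
\ref{gauge}, such framings can be chosen locally continuously. So $T'$ is open in a
principal $G_2^\C$-bundle over an open subset of $T_1$. In particular
$\pi':T'\to B_{1,\Gamma}$ is an oriented topological submersion, say of fiber
dimension $k$.

Consider the operation of pulling $\alpha$ back to $T_{12}$ and capping with
$e_2^*\mathrm{th}_{E_2}$. It is induced by a morphism
$\Q[k]\to\pi'^{\,!}\Q\cong\Q[k]$ on $T'$. Hence it equals $\pi'^*$ multiplied by a
locally constant function. We evaluate this function at points over $B_1^\circ$,
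which are dense in $T'$.

There the curves and the bases are smooth, so ordinary Fredholm theory applies.
Linearize the equation in $u$, in $e_1$ and along the fibers of $B_{12}\to B_1$. The
result is an extension of $D_{\mathbf x}\oplus\lambda_1$ by a complex linear
operator. The latter is the sum of $\db$ on $\mathcal O\oplus\End W_2$ and the
Kodaira-Spencer map of the fiber. Both operators are onto. Hence $e_2$ is transverse
to zero. The orientations agree, since complex orientations are multiplicative in
exact sequences. So the function is $1$. Capping with $e_1^*\mathrm{th}_{E_1}$
finishes the proof.\epf

\subsection{Relative invariants}
On $B_\Gamma$, the section $\sigma_i$ vanishes at the $j$-th marking whenever
$\ell_{ij}>0$. So the evaluation maps take values in the spaces described in the
introduction, and \eqref{inv} is defined.

\medskip
\noindent{\bf Proof of Theorem \ref{main}. }Only deformation invariance remains. By
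Proposition \ref{exist}, it suffices to treat a path $J^t$ of admissible structures
over a short compact interval $I$. The same $\Lambda$, $W$, $\mathfrak P_0$ and
$\kappa$ work for all $t\in I$. Formula \eqref{Y} defines a target over
$B_\Gamma\times I$. The parametrized moduli space is compact, by the proof of
Theorem \ref{compact}. The cycles $B_\Gamma\times\{t\}$ are homologous in
$B_\Gamma\times I$. By (V1), the virtual cycles have the same image in the homology
of the parametrized space, over which the integrands of \eqref{inv} extend. Lemma
\ref{indep} lets us pass from one interval to the next.\epf

\begin{corollary}\label{nonsimple}
Let $D$ be any normal crossing symplectic divisor in a compact symplectic orbifold,
and let $J$ be admissible. The space of nondegenerate stable maps with given genus,
class, sectors and contact orders is open in a compact metrizable space with a
virtual fundamental cycle. The resulting invariants are symplectic deformation
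invariants.
\end{corollary}

\pf Take the union of the spaces $\om_{\hat\Gamma}(\hat X,\hat D)$ from Lemma
\ref{blowup}, over all lifts $\hat\Gamma$ of the discrete data. The given data
determine the area in $\hat X$, so only finitely many of these spaces are nonempty.
A path of admissible structures gives a smooth family of simple pairs with tame
adapted structures. Now apply Theorem \ref{main}.\epf

\subsection{Comparison with the algebraic cycle}\label{s_alg}
Let $(X,D)$ be as in Theorem \ref{comp}, and let $\mathfrak M$ be the stack of
systems. The morphism from stable maps to $\mathfrak M$ has a perfect obstruction
theory, given by the cohomology of $u^*T_X(-\log D)$. The {\em algebraic virtual
cycle} is the virtual pull-back \cite{Ma} of the closure of the nondegenerate locus
in $\mathfrak M$. We use that virtual pull-backs are functorial and commute with
proper push-forward, flat pull-back and Gysin maps \cite[\S4]{Ma}.

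By \cite[\S5]{Kr} and \cite[Theorem 1.1]{To}, $X$ has an algebraic vector bundle $W$
with quasi-affine frame bundle. Use this $W$, an ample $\Lambda$, and Chern
connections. Then $P$ is quasi-affine and $Y\to\CC$ is a smooth algebraic morphism.
The cohomology of $u^*T^v$ defines a virtual pull-back $Y^!_{alg}$ on equivariant
Chow groups. There is an exact sequence
$$0\to\mathcal O\oplus\End W\to T^v\to T_X(-\log D)\to0,$$
whose first term governs the smooth morphism $[B/G^\C]\to\mathfrak M$. By
functoriality, the algebraic virtual cycle is $Y^!_{alg}[B_\Gamma]$.

\medskip
\noindent{\bf Proof of Theorem \ref{comp}. }We write $\pi$ for the projection of a
family of curves. All constructions are $G^\C$-equivariant.

{\em Step 1: affine targets.} Suppose first that a target is an affine subbundle of a
vector bundle $\V$ with $R^1\pi_*\V=0$. Thus it is $\phi^{-1}(c)$, for a surjection
$\phi:\V\to\mathcal N$ and a section $c$ of $\mathcal N$. Its space of sections is the
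zero locus of the section $\phi-c$ of the vector bundle $\pi_*\mathcal N$ over
$R=\pi_*\V$. Its obstruction theory is that of this zero locus. So the algebraic
pull-back of a cycle is its pull-back to $R$, capped with the localized Euler class of
$\phi-c$. In homology this is the cap product with the Thom class
\cite[Chapter 19]{Fu}.

On the topological side, choose a perturbation by $\ker\phi$-valued forms on $\CC$. Let
$\tilde T$ be the space of solutions of $\db v+\lambda(e)=0$ with $v$ a section of $\V$.
For such $v$ the section $\phi(v)-c$ is holomorphic. Both
$e:\tilde T\to E$ and $\phi-c:\tilde T\to\pi_*\mathcal N$ are fiberwise surjective complex
affine maps. Their zero sets are $R$ and $T$, respectively. Capping with the two Thom
classes in either order shows that the two pull-backs agree.

{\em Step 2: deformation to an affine target.} Restrict $Y$ to $B_\Gamma$. Embed $P$
equivariantly in a representation of $H$. This exhibits $Y$ as an open part of the zero
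scheme of a fiberwise polynomial map $\Phi:\V\to\V'$ of vector bundles on $\CC$. We may
assume that $R^1\pi_*$ vanishes for $\V$ and $\V'$. Indeed, for $k$ large we can tensor
with $\A^k\otimes\pi^*(\pi_*\A^k)^\vee$, which contains $\mathcal O$ as a subbundle; we
then homogenize the equations and add linear ones. Thus $\Phi$ induces a polynomial map
$R\to R'$ between the vector bundles $R=\pi_*\V$ and $R'=\pi_*\V'$ over $B_\Gamma$.

Let $B'$ be the closure of
$$\{(r,c,z)\in (R\oplus R')\times\C^*:\ \Phi(r)=zc\}$$
in $(R\oplus R')\times\C$. Over the pulled-back family of curves, define
$$Y'=\Big\{v\in\V:\ r+zv\in Y,\quad c+\frac{\Phi(r+zv)-\Phi(r)}{z}=0\Big\}.$$
The left side of the equation is the regular function $\Phi(r+zv)/z$. Locally, the ideal
of $Y$ is generated by some components of $\Phi$ with independent vertical differentials.
Since $z$ is not a zero divisor, the same components of $\Phi(r+zv)/z$ generate the ideal
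of $Y'$. Their differentials in $v$ are again independent. So $Y'$ is smooth over the
curve, and hence a target.

A section $v$ of $Y'$ gives a section $u=r+zv$ of $Y$. Conversely, $(u,v,z)$ determines
$r=u-zv$ and $c=(\Phi(u-zv)-\Phi(u))/z$. The point $(r,c,z)$ lies in $B'$, also for
$z=0$ by continuity. Hence the sections of $Y'$ with $u\in S_\Gamma$ form the product
$$(S_\Gamma\times_{B_\Gamma}R)\times\C .$$
Let $[B'_z]$ be the fiber cycles of $B'$. By (V1), $Y'^{\,!}[B'_0]$ and
$Y'^{\,!}[B'_1]$ are the same class on $S_\Gamma\times_{B_\Gamma}R$. The same holds for
$Y'^{\,!}_{alg}$, because it commutes with Gysin maps.

Over $z=0$, sections exist only where $r$ is a section of $Y$. There $Y'$ is the affine
subbundle $c+d\Phi_r(v)=0$, so the two theories agree by Step 1. Over $z=1$, we have
$B'_1=R$, and $Y'$ is isomorphic to the pull-back of $Y$. So $Y^![B_\Gamma]$ and
$Y^!_{alg}[B_\Gamma]$ have the same pull-back to the vector bundle
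$S_\Gamma\times_{B_\Gamma}R$. Hence they are equal in homology.

{\em Step 3: log maps.} Let $X$ be a manifold; we may then restrict to untwisted curves.
Let $\mathfrak M^{log}$ be the stack of basic prestable log maps to $[\C/\C^*]^N$ with
contact orders $\ell_{ij}$. By \cite[\S1.6]{AW}, it is log smooth, and the virtual class of
stable log maps to $(X,D)$ is the virtual pull-back of $[\mathfrak M^{log}]$. Let
$B^{log}=B\times_{\mathfrak M}\mathfrak M^{log}$. By log smoothness, the locus with trivial
log structure is dense in $B^{log}$. This locus is $B^\circ$.

The map $B^{log}\to B$ is finite. To see this, note that the framings embed the curves in
a product of projective spaces, from which the $L_i$ are pulled back. The $\sigma_i$ lift
these embeddings to a fiber product $Z$ of $\mathbb P^1$-bundles. Then $B^{log}\to B$ is a
base change of the map from stable log maps to stable maps, for $Z$ with its zero sections.
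That map is finite by \cite[\S3]{AC}.

So $[B^{log}]$ pushes forward to $[B_\Gamma]$. Since virtual pull-back commutes with proper
push-forward, the last assertion of the theorem follows.\epf

\section{The degeneration formula}\label{s6}

Let $\mathcal X$ be a symplectic orbifold with a tame $J$. Let $t:\mathcal X\to\Delta$ be a
proper holomorphic map to a disc, submersive away from the central fiber. Suppose that the
central fiber is a simple normal crossing divisor with components $\{s_i=0\}$,
$1\le i\le N$, where $\nabla^{0,1}s_i=0$. Suppose also that $t=s_1\cdots s_N$ in a
trivialization of $\bigotimes L_i$. Semistable degenerations of K\"ahler orbifolds are
examples.

Fix a genus, a class in $H_2(|\mathcal X|,\Z)$ and sectors of $\mathcal X$. Let $\om(X_t)$
be the space of stable maps to the fiber $X_t$ with these data. Let $\om$ be the union of
these spaces over a closed disc about $0$.

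We repeat \S\ref{s4} and \S\ref{s5}, using only frames of the $L_i$ whose product is $1$.
The torus in $H$ becomes $(\C^*)^{N-1}$. The map $s:P\to\C^N$ is still a submersion: on
$X_0$ by transversality, and elsewhere because $t$ is one. The product
$t=\sigma_1\cdots\sigma_N$ is now a function on $B$. Let $B_{deg}$ be the closure of the
smooth open set $\{t\ne0\}$, and let $\nu:\tilde B\to B_{deg}$ be its normalization.

A {\em type} $\tau$ is the dual graph of a twisted curve, with a subset
$I_v\subset\{1,\dots,N\}$ for each vertex and a slope $k_e\in\Z^N$ of coordinate sum zero for
each oriented edge. A {\em realization} of $\tau$ consists of integers $l_e>0$ and vectors
$h(v)\in\Z_{\ge0}^N$ with support $I_v$, such that
$$h(v')-h(v)=l_ek_e\qquad\mbox{for each edge $e$ from $v$ to $v'$.}$$
Its {\em height} is $\sum_ih_i(v)$, which does not depend on $v$. The type is {\em rigid} if
it has realizations of positive height and they are all proportional. In that case
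$\mu(\tau)$ denotes the least height.

\begin{lemma}\label{rigid}
Each irreducible component $Z$ of $\{t=0\}\subset\tilde B$ determines a rigid type $\tau$,
and $t$ vanishes along $Z$ to order $\mu(\tau)$.
\end{lemma}

\pf Near a general point $z$ of $Z$, the space $\tilde B$ is smooth, $Z=\{p=0\}$ for a
coordinate $p$, and the curves off $Z$ are smooth. The node parameters $t_e$ and the sections
$\sigma_i$ vanish only over $Z$. So, up to units, $t_e=p^{l_e}$, and $\sigma_i=p^{h_i(v)}$
along the smooth part of the component $v$.

Restrict to an arc through $z$ transverse to $Z$. Consider a node $xy=t_e$, where $x$ is the
coordinate on $v$ and $y$ the coordinate on $v'$. A function that vanishes only on the central
fiber is a unit times a monomial in $p,x,y$. So if $h_i(v')\ge h_i(v)$, then up to a unit
$$\sigma_i=p^{h_i(v)}x^{k_{e,i}},\qquad h_i(v')-h_i(v)=l_ek_{e,i}.$$
The other case is symmetric. This defines a type $\tau$ with a realization $(l,h)$, whose
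height is the order of $t$ along $Z$. It remains to show that every realization $(l',h')$ is
an integer multiple of $(l,h)$.

Introduce a second parameter $q$ with $|q|<2$. Replace $t_e$ by $t_eq^{l'_e}$. In the local
equations of the $\sigma_i$, replace $p^{h_i(v)}$ by $p^{h_i(v)}q^{h'_i(v)}$. Since $(l',h')$
has the same slopes, these equations define Cartier divisors on the new family of curves, and
their transition functions do not involve $q$. Their sum is the divisor of $t\,q^{\mu'}$,
where $\mu'$ is the height of $(l',h')$. Since $h$ and $h'$ have the same supports, the
resulting family of systems is constant along $p=0$. Along $q=1$ it is the original arc.

Extend $\Lambda$, $W$ and the framing, keeping both properties. We get a map from the
$(p,q)$-bidisc to $B_{deg}$. It lifts to $\tilde B$, because the bidisc is normal and $\nu$ is
an isomorphism where $t\ne0$. As $\nu$ is finite, the lift sends the connected set $\{p=0\}$ to
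$z$. Now restrict the lift to the $q$-disc at a small fixed $p\ne0$. The equation of $Z$
vanishes at $q=0$ to some order $a$. Comparing the orders of $t_e$ and $\sigma_i$ gives
$(l',h')=a\,(l,h)$.\epf

Let $[B_\tau]$ be the sum of $\nu_*[Z]$ over the components $Z$ of type $\tau$. Let
$\om_\tau$ be the compact space of stable maps to $X_0$ that lie over its support. Let
$[\om_\tau]^{vir}$ correspond to $Y^![B_\tau]$ under \eqref{descend}. The proof of Lemma
\ref{indep} applies to all classes on $B_{deg}$, so this class is independent of the auxiliary
choices.

\begin{theorem}\label{degthm}
For each $t\ne0$ in the closed disc, formula \eqref{deg} holds in $H_*(\om)$.
\end{theorem}

\pf By Lemma \ref{rigid}, the fiber cycle of $B_{deg}$ over $0$ is
$\sum_\tau\mu(\tau)[B_\tau]$. Over the closed disc it is homologous to the fiber cycle $[B_t]$.
On $B_t$ the $\sigma_i$ trivialize the $L_i$. So $B_t$ is the base of the construction for the
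pair $(X_t,\emptyset)$, with some extra framings, and $Y$ is the corresponding target. By (V2),
$Y^![B_t]$ gives $[\om(X_t)]^{vir}$. Now apply (V1).\epf

\appendix
\section{Gluing}

We prove Theorem \ref{glue} near a regular point $\mathbf x_0=(b_0,u_0,e_0)$. We often use the
following standard fact.
\begin{itemize}
\item[(W)] If $J_k\to J$ in $C^\infty$, a locally uniformly convergent sequence of
$J_k$-holomorphic maps on a Riemann surface converges in $C^\infty_{loc}$.
\end{itemize}
Indeed, equicontinuity rules out bubbling, and then \cite[Appendix B]{MS} applies. A solution of
the perturbed equation is holomorphic for a sheared structure on $Y_b$, so (W) applies to it too.

\subsection{Estimates on necks}
Give $N_t$, $|t|\le\frac14$, the cylindrical metric, and let $\rho=\max(|x|,|y|)$. For
$\delta\in\{\frac12,\frac34\}$, define norms on one-forms $\alpha$ and functions $\xi$ by
$$\|\alpha\|_\delta=\big\|\rho^{-\delta}(|\alpha|+|\nabla\alpha|)\big\|_{L^2},\qquad
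\|\xi\|_\delta=\sup|\xi|+\|d\xi\|_\delta .$$
For $t=0$, functions must be continuous at the node. The boundary value $\tr\xi$ lies in the fixed
space $W^{3/2,2}(S^1\sqcup S^1)$. Let $\Pi$ be the projection onto the span $\mathcal H$ of the
modes $x^k$, $k\ge0$, on $|x|=1$ and the modes $y^k$, $k\ge1$, on $|y|=1$. All functions below take
values in a representation of $\Z_r$ and are equivariant.

\begin{lemma}\label{linear}
The map $\xi\mapsto(\db\xi,\Pi\tr\xi)$ is an isomorphism for these norms. It and its inverse are
bounded uniformly in $t$.
\end{lemma}

\pf Write $x=e^{p+\ii q}$. The Fourier coefficients in $q$ satisfy equations
$\xi_k'-k\xi_k=f_k$. The projection $\Pi$ prescribes the value $h_k$ of $\xi_k$ at the end
$|x|=1$ if $k\ge0$, and at the other end if $k<0$. The solution operator therefore has kernel
bounded by $e^{-|k||p-p'|}$. Since $\log\rho$ is $1$-Lipschitz, Young's inequality gives
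$$\|\rho^{-\delta}\xi_k\|_{L^2}\le\frac{\|\rho^{-\delta}f_k\|_{L^2}}{|k|-\delta}
+\frac{|h_k|}{\sqrt{2(|k|-\delta)}}\qquad(k\ne0).$$
Multiply by $k^2$ and sum the squares. This bounds two $q$-derivatives, and the equation bounds the
others. For $k=0$ we integrate $\xi_0'=f_0$, through the node if $t=0$, and use that
$\|\rho^\delta\|_{L^2}$ is bounded.\epf

At a node, use (Y2) to choose coordinates $\zeta=(w,\xi)$ on $U'\times U''$. We center them at the
value of $u_0$, make $\Z_r$ act linearly, and arrange that $J_{b_0}(0)=\ii$. Where $J_b$ is close to
$\ii$, a map $\zeta$ is $J_b$-holomorphic exactly when
\begin{equation}\label{neck}
\db\zeta=(a_b(\zeta)\,d\zeta)^{0,1},\qquad a_b=\tfrac{\ii}2(J_b-\ii).
\end{equation}
The $w$-component of this equation says that $w$ is holomorphic, which holds for $w=w_b$. So a
holomorphic section is a solution $\xi$ of the $\xi$-component.

Dilate the coordinates and take $b$ near $b_0$. Then $\|a_b\|_{C^4}\le\epsilon$ on a large fixed ball,
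with $\epsilon$ as small as we wish. By the Sobolev inequalities on unit cylinders, the right side of
\eqref{neck} and its first two derivatives in $\zeta$ are $O(\epsilon)$ on bounded sets, uniformly in
$t$. If $|d\zeta|\le1$, the right side has norm at most $C\epsilon\|\zeta\|_\delta$. By Lemma
\ref{linear}, any solution with $|d\zeta|\le1$ thus satisfies
\begin{equation}\label{apriori}
\|\zeta\|_\delta\le C\|\tr\zeta\| .
\end{equation}
The same estimate holds for $w$.

Next shrink the neck, by rescaling $x$ and $y$, so that $\lambda$ vanishes on it and $u_0$ has very
small norm there. By (W), applied on unit cylinders, and by \eqref{apriori}, the norm
$\|w_b\|_{3/4}$ is small for $b$ near $b_0$. For the same reason, $\|\xi\|_{3/4}$ is small for every
point of $T$ near $\mathbf x_0$.

By Lemma \ref{linear} and the contraction principle, for each $h$ in a fixed ball of $\mathcal H$
there is a unique solution $\xi_b(h)$ with $\Pi\tr\xi=h$ and $\|\xi\|_{1/2}\le1$. The contraction
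works for both weights, so also $\|\xi_b(h)\|_{3/4}\le1$. The maps $h\mapsto\xi_b(h)$ are uniformly
bounded in $C^2$. Set $\Theta_b(h)=\tr\xi_b(h)$.

\begin{lemma}\label{cont}
On a slightly smaller ball, $\Theta_b$ depends continuously on $b$ in the $C^1$ norm. Moreover,
$\xi_b(h)$ is continuous in $(b,h)$ for uniform convergence.
\end{lemma}

\pf By interpolation with the $C^2$ bound, it suffices to prove continuity in $b$ uniformly in $h$. Let
$b\to b_1$. If $t(b_1)\ne0$, identify the compact annuli $N_{t(b)}$ with one another. By (W) the
contractions then converge, and so do their fixed points.

Suppose $t(b_1)=0$, and write $t=t(b)$. Let $\zeta_1=(w_{b_1},\xi_{b_1}(h))$, and define on $N_t$
$$\zeta^\sharp(x,y)=(w^\sharp,\xi^\sharp)=\zeta_1(x,0)+\zeta_1(0,y)-\zeta_1(0,0).$$
Its $\frac34$-norm is bounded. On the half $|x|\ge|y|$ we have
$\rho^{-1/2}\le|t|^{1/8}|y|^{-3/4}$. So on this half $\zeta^\sharp-\zeta_1(x,0)$ has $\frac12$-norm
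$O(|t|^{1/8})$. The other half is symmetric. Hence $\zeta^\sharp$ solves \eqref{neck} for $b_1$, and has
the boundary values of $\zeta_1$, up to errors $O(|t|^{1/8})$.

Also $\|w_b-w^\sharp\|_{1/2}\to0$. Indeed, the region $\rho\le\eta$ contributes $O(\eta^{1/4})$, by the
bounds for the weight $\frac34$, and (W) applies on the region $\rho\ge\eta$. Finally $a_b\to a_{b_1}$.
So $\xi^\sharp$ is a fixed point of the contraction for $(b,h)$ up to an error that tends to zero
uniformly in $h$. Therefore $\|\xi_b(h)-\xi^\sharp\|_{1/2}\to0$ uniformly in $h$, which proves both
claims.\epf

\subsection{Local homeomorphism}
Remove the necks from the curves. The remainders are identified with one compact orbifold surface
$\Sigma$, using $x$ and $y$ near the boundary. By (Y1), sections of $Y_b$ over $\Sigma$ near $u_0$ are
identified with small sections $v$ of the fixed bundle $u_0^*T^v$. For $v$ of class $W^{2,2}$, and with one
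$h$ for each node, set
$$\Psi_b(v,h,e)=\big(\db_bv+\lambda_b(e)(v),\ \tr v-\Theta_b(h)\big)\in
W^{1,2}(\Sigma)\oplus W^{3/2,2}(\partial\Sigma).$$
Here $\tr v$ is written in the neck coordinates. These are $C^1$ maps between open subsets of fixed Hilbert
spaces. By Lemma \ref{cont}, they and their derivatives are jointly continuous in $(b,v,h,e)$.

A zero of $\Psi_b$ gives a continuous weak solution on $\CC_b$. It is smooth on each branch, by elliptic
regularity and removal of singularities. The resulting map from the zero set to $T$ is continuous, by Lemma
\ref{cont}. Its image contains a neighborhood of $\mathbf x_0$, by \eqref{apriori} and the uniqueness of
$\xi_b(h)$. Its inverse is given by restriction to $\Sigma$, which is continuous by (W).

The linearized neck problem is uniquely solvable. So restriction identifies
$\ker(D_{\mathbf x}\oplus\lambda)$ with $\ker d\Psi_b$.

We check that $d\Psi_{b_0}$ is onto at $\mathbf x_0$. Given $(\eta,\beta)$, subtract the image of a section
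with suitable boundary value and normal derivative, so that $\beta=0$ and $\eta|_{\partial\Sigma}=0$. Extend
$\eta$ by zero to a $W^{1,2}$ form on the closed curve. By regularity, it is
$D_{\mathbf x_0}v+\lambda(e)$ for some $v$ and $e$. On the necks $v$ solves the homogeneous equation, so its
boundary value is $d\Theta_{b_0}(h)$ for some $h$. This gives a preimage.

The implicit function theorem with a continuous parameter now gives the product chart. The chart is $C^1$ along
the fibers, with jointly continuous derivative. On the chart, $\ker(D_{\mathbf x}\oplus\lambda)$ has constant
dimension, equal to the index. So all its points are regular.

\subsection{Orientations}
For $\tau\in[0,1]$, let $D^\tau_{\mathbf x}$ be the complex linear part of $D_{\mathbf x}$ plus $\tau$ times its
antilinear part. Choose a perturbation $(E',\lambda')$ supported in $\Sigma$ such that
$D^\tau_{\mathbf x_0}\oplus\lambda\oplus\lambda'$ is onto for all $\tau$. We claim that the kernels
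$K_{\mathbf x,\tau}$ of the operators $D^\tau_{\mathbf x}\oplus\lambda\oplus\lambda'$ form a vector bundle for
$\mathbf x$ near $\mathbf x_0$.

On a neck, the equation $D^\tau_{\mathbf x}\eta=0$ has the form
$$\db\eta=\big(a(\zeta)\,d\eta+c_\tau(\zeta)(\eta,d\zeta)\big)^{0,1}.$$
Here $c_\tau$ is bilinear in $(\eta,d\zeta)$ and linear in the first derivatives of $J_b$, so both coefficients
are $O(\epsilon)$. Lemma \ref{linear} gives $\|\eta\|_\delta\le C\|\tr\eta\|$.

Take a sequence of kernel elements, normalized in the supremum norm, whose parameters converge. By this estimate
and interior elliptic estimates, a subsequence converges uniformly to a nonzero element of the limiting kernel.
Choose finitely many points of $\Sigma$ at which evaluation, together with the $E\oplus E'$-components, is
injective on the limiting kernel. It is then injective on nearby kernels, and every limit of their images lies in
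the image of the limiting kernel. So $\dim K_{\mathbf x,\tau}$ is upper semicontinuous. It is also at least the
index, with equality at $\mathbf x_0$. Hence it is constant near $\mathbf x_0$, and the images vary continuously in
a Grassmannian. This proves the claim.

At $\tau=0$ the kernels are complex vector spaces, so they are continuously oriented. This orients the kernels at
$\tau=1$. The exact sequence
$$0\to\ker(D_{\mathbf x}\oplus\lambda)\to K_{\mathbf x,1}\to E'\to0$$
then orients the tangent spaces of the fibers of $T^{reg}\to B$. Enlarging $E'$ does not change the result. The
derivative of the chart, evaluated at points of $\Sigma$, is continuous. So the orientation is locally constant in
the chart. This completes the proof of Theorem \ref{glue}.

\end{document}
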